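\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\V}{\mathbb V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\Mon}{\mathrm{Mon}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Prym}{\mathrm{Prym}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Monodromy of the Hitchin Map for Reductive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{introduction}

We determine the monodromy group of the Hitchin fibration for every complex reductive group over every curve of genus at least two. We encode the homology of a smooth fiber by a graph on the curve whose edges are labelled by roots, find generators for the monodromy in these terms, and describe the group they generate by explicit congruences.

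Let $M$ be a compact Riemann surface of genus $g$ and $L$ a line bundle of degree $l$ on $M$. The main case is the canonical bundle, $L=K$. Let $G$ be a complex simple group with Lie algebra $\fg$, Cartan subalgebra $\ft$, Weyl group $W$, rank $r$, Coxeter number $h$, and degrees $d_1\le\dots\le d_{r-1}<d_r=h$. The Hitchin map \cite{Hitchin} sends an $L$-valued $G$-Higgs bundle to its invariants in
\[
H=\bigoplus_{j=1}^r H^0(M,L^{d_j}).
\]
A point $a\in H$ defines a cameral cover $\tilde M_a\to M$, the pullback of $\ft\to\ft/W$. Let $H^s$ be the set of $a$ whose discriminant has simple zeroes. For $a\in H^s$, the components of the Hitchin fiber are torsors over an abelian variety $\Prym_a$, and
\[
\V=H_1(\Prym_a,\Q)=H_1(\tilde M_a,\Q)\otimes_W\ft_\Q ,
\]
where $\ft_\Q$ is the rational span of the coroots \cite{DG,DP,Ngo}. Let $\Mon\subset\Sp(\V)$ be the image of $\pi_1(H^s)$. This group depends on $G$ only through $\fg$, and its restriction to the lattice $H_1(\Prym_a,\Z)$ is the integral monodromy group.

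For $SL_2$ over a hyperelliptic curve, Copeland \cite{Copeland} showed that $\Mon$ is generated by $-1$ and transvections attached to the edges of a graph. Schaposnik \cite{Schaposnik} studied the reduction modulo $2$. Baraglia and Schaposnik \cite{BS} extended the rank two results to other curves and line bundles, and found the group modulo $2$. The strongest result we know is due to Baraglia \cite{Baraglia}, who identified the monodromy for $SL_n$ and $GL_n$ with that of an explicit vanishing lattice in Janssen's classification \cite{Janssen}. We know of no such result outside type $A$. When there are two root lengths there are two kinds of transvection, and Janssen's theory describes only the subgroup generated by each kind separately.

Until Section \ref{sec.genus2} we assume
\begin{equation}\label{eq.hyp}
l\ge g,\qquad n:=hl\ge\max\{6,\,2g+1\}.
\end{equation}
If $g\ge2$, this holds whenever $L=K$ or $l>2g-2$, with one exception: $\fg=\mathfrak{sl}_2$, $g=2$, $L=K$. Theorem \ref{thm.genus2} settles that case.

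Let $m\in\{1,2,3\}$ be the ratio of the squared root lengths. Let $\Phi_1$ be the set of long roots and $\Phi_2$ the set of short roots, and put $m_1=1$, $m_2=m$. If $m=1$, all roots are long and the index $i$ takes only the value $1$. Call $\Phi_i$ \textbf{orthogonal} if any two of its roots are orthogonal or proportional. This happens for $A_1$, the short roots of $B_r$, and the long roots of $C_r$. In Sections \ref{sec.homology}--\ref{sec.pairings} we construct the following objects.
\begin{itemize}
\item A graph $\Gamma\subset M$ with a set $B$ of $n$ vertices and edge set $E$, and classes $e\otimes\alpha\in\V$ for edges $e$ and roots $\alpha$.
\item Lattices $mV_2\subset V_1\subset V_2$ in $\V$, where $V_i$ is spanned by the $e\otimes\alpha$ with $\alpha\in\Phi_i$, and $V_2=V_1$ if $m=1$.
\item An explicit symplectic form $\la\ ,\ \ra$ with $\la V_1,V_2\ra\subset\Z$. We put $\la\ ,\ \ra_i=m_i\la\ ,\ \ra$, and let $V_1^+$ and $V_2^+$ be the duals, under $\la\ ,\ \ra$, of $V_2$ and $V_1$ respectively.
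\item An explicit quadratic refinement $q_i:V_i\to\F_2$ of $\la\ ,\ \ra_i$. It exists whenever $l$ is even, in particular for $L=K$. Proposition \ref{prop.q} gives the exact criterion.
\item For orthogonal $\Phi_i$, a surjection $\partial_i$ from $V_i$ to the space $P(B)$ of even subsets of $B$ modulo complementation.
\end{itemize}

\begin{theorem}\label{thm.main}
Let $\fg$ be simple and assume \eqref{eq.hyp}. Then $\Mon$ is generated by the transvections
\[
x\mapsto x+\la x,e\otimes\alpha\ra_i\;e\otimes\alpha\qquad(e\in E,\ \alpha\in\Phi_i).
\]
It consists of exactly those $u\in\Sp(\V)$ such that, for each $i$:
\begin{itemize}
\item[(a)] $ux-x\in V_i$ for all $x\in V_i^+$;
\item[(b)] if $q_i$ exists, $q_i(ux-x)\equiv\la ux,x\ra_i\pmod 2$ for all $x\in V_i^+$;
\item[(c)] if $\Phi_i$ is orthogonal, $\partial_i\circ u=\pi\circ\partial_i$ for some permutation $\pi$ of $B$.
\end{itemize}
\end{theorem}

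\begin{corollary}\label{cor.main}
The group $\Mon$ has finite index in $\Sp(V_1)$. In types $E_8$, $F_4$ and $G_2$ it is the full stabilizer in $\Sp(\V)$ of the lattices $V_i$ and the forms $q_i$.
\end{corollary}

The generators are found in Proposition \ref{prop.gen}, and the group is identified in Section \ref{sec.monodromy}. Section \ref{sec.reductive} passes from simple to reductive groups.

The use of a graph goes back to \cite{Copeland}. From \cite{Baraglia} we take two ideas: to work near a cyclic point of $H$, and to apply Janssen's theorems. For $SL_2$, conditions (b) and (c) appear in a different form in \cite{BS}. What we add is a model for the lattices and quadratic forms in terms of a Coxeter element, valid in all types, and an analysis of how the two kinds of transvection interact.

\section{Coxeter elements}\label{sec.coxeter}

This section fixes notation and recalls the facts about $W$ that we need. Identify $\ft$ with its dual by the invariant form for which long roots have $(\alpha,\alpha)=2$, and put $(\ ,\ )_i=m_i(\ ,\ )$. The coroot of $\alpha\in\Phi_i$ is $m_i\alpha$. Let $\Lambda_1,\Lambda_2$ be the coroot and root lattices, and $\Pi_1,\Pi_2$ the coweight and weight lattices. Then:
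\begin{itemize}
\item $m\Lambda_2\subset\Lambda_1\subset\Lambda_2$, and $\Lambda_i$ is spanned by $\Phi_i$ and is even for $(\ ,\ )_i$;
\item $\Pi_1$ is dual to $\Lambda_2$, $\Pi_2$ is dual to $\Lambda_1$, and $W$ acts trivially on $\Pi_i/\Lambda_i$.
\end{itemize}

Order the simple roots $\alpha_1,\dots,\alpha_r$ so that one colour class of the Dynkin diagram comes first, and let $c=s_{\alpha_1}\cdots s_{\alpha_r}$. The following are classical.
\begin{itemize}
\item[(F1)] Every root has the form $\pm c^k\alpha_j$ \cite[VI.1.11]{Bourbaki}.
\item[(F2)] The Hurwitz action of the braid group is transitive on factorizations of $c$ into $r$ reflections (Deligne; see \cite[Proposition 1.6.1]{Bessis}).
\item[(F3)] Write points of $\ft/W$ as $(y,z)$, where $z$ is the invariant of degree $h$. The punctured axis $y=0$, $z\ne0$ misses the discriminant, and the monodromy of $\ft\to\ft/W$ around it is a Coxeter element \cite{Springer}.
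\end{itemize}
The discriminant is reduced and has weighted degree $rh$. By (F3) it is, up to a constant, $\prod_{k=1}^r(z-z_k(y))$, with $z_k(0)=0$ and with the $z_k(y)$ distinct for general $y$.

Since $1-c$ is invertible, we may define a $c$-invariant bilinear form
\[
\chi(\lambda,\mu)=((1-c)^{-1}\lambda,\mu),\qquad\chi_i=m_i\chi .
\]

\begin{lemma}\label{lem.chi}
We have $(1-c)\Pi_i=\Lambda_i$. The form $\chi$ is integral on $\Lambda_1\times\Lambda_2$ and on $\Lambda_2\times\Lambda_1$, and $\chi(\alpha_j,\alpha_k)=0$ for $j<k$. Moreover
\[
\chi(\lambda,\mu)+\chi(\mu,\lambda)=(\lambda,\mu)=\chi(\lambda,(1-c^{-1})\mu).
\]
In particular $\chi_i$ is integral on $\Lambda_i$, and $\chi_i(\alpha,\alpha)=1$ for $\alpha\in\Phi_i$.
\end{lemma}

\begin{proof}
If $\omega_j$ is the $j$th fundamental weight, then $(1-c)\omega_j=s_{\alpha_1}\cdots s_{\alpha_{j-1}}\alpha_j$. This is $\alpha_j$ plus an integral combination of earlier simple roots. The same holds for coweights and coroots, which gives the first two sentences. The identities follow because the adjoint of $c$ is $c^{-1}$ and $(1-c)^{-1}+(1-c^{-1})^{-1}=1$.
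\end{proof}

\section{Homology of the cameral cover}\label{sec.homology}

Here we describe $\V$ by chains on $M$. Let $a\in H^s$, and let $\Lambda$ be $\Lambda_1$, $\Lambda_2$ or $\ft_\Q$. Away from the branch points, the cameral cover makes $\Lambda$ a local system. Take a cell decomposition with the branch points among its vertices, and form cellular chains with coefficients in $\Lambda$, with one change: at a branch point with monodromy $s_\alpha$, the group of $0$-chains is $\Lambda/(\Lambda\cap\Q\alpha)$. Thus a $1$-cycle may end at such a point if its coefficient there is a multiple of $\alpha$.

For $\Lambda=\ft_\Q$ this complex is $C_\bullet(\tilde M_a)\otimes_W\ft_\Q$, so its first homology is $\V$. Define $V_i\subset\V$ to be the image of the first homology for $\Lambda=\Lambda_i$. These lattices form local systems over $H^s$.

Every class in $\V$ has a representative missing the branch points, since an end with coefficient $\alpha$ can be replaced by a small circle with coefficient $\pm\alpha/2$. Counting crossings, with signs and with the products $(\ ,\ )$ of the coefficients as weights, defines $\la\ ,\ \ra$. This is a nonzero multiple of the form induced from $\tilde M_a$, so it is symplectic. For $v\in V_i$ put
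\[
T_v^{(i)}x=x+\la x,v\ra_i\,v .
\]
We omit the superscript when $i$ is clear.

\begin{remark}
Let $L=K$. By \cite[Theorem A and its proof]{DP}, the lattice $H_1(\Prym_a,\Z)$ is $V_1^+$ if $G$ is adjoint and $V_1$ if $G$ is simply connected. The lattices $V_2^+$ and $V_2$ play the same roles for the Langlands dual Lie algebra. The proofs below do not use this.
\end{remark}

\begin{lemma}\label{lem.PL}
Let $\gamma$ be an embedded arc joining two branch points and missing the others. Suppose that, trivializing along $\gamma$, both have monodromy $s_\alpha$ with $\alpha\in\Phi_i$. Then $\delta=\gamma\otimes\alpha$ lies in $V_i$, and a half twist along $\gamma$ acts by $T_\delta^{\pm1}$.
\end{lemma}

\begin{proof}
Near $\gamma$ the coefficients split into the trivial system $\alpha^\perp$ and the system $\Q\alpha$, which has monodromy $-1$ at both ends. On the second summand we are computing the anti-invariant homology of a double cover, where the half twist lifts to a Dehn twist. A strand crossing $\gamma$ with coefficient $\lambda$ therefore changes by $\pm\gamma\otimes(\lambda-s_\alpha\lambda)=\pm m_i(\lambda,\alpha)\delta$, with the sign determined by the crossing.
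\end{proof}

A closed disk in $M$ is a \textbf{Coxeter disk} for $a$ if it contains exactly $r$ branch points, counted with multiplicity, none lies on its boundary, and the monodromy of the boundary is a Coxeter element.

\begin{lemma}\label{lem.disks}
Let $D$ be a disjoint union of Coxeter disks for $a\in H^s$. The homology defined above equals the homology of $M$ relative to $D$. Hence a motion of the branch points inside $D$ has no effect on $\V$ or $V_i$.
\end{lemma}

\begin{proof}
By (F2) we can join a point of one disk to its branch points by disjoint arcs along which the monodromies are $s_{\alpha_1},\dots,s_{\alpha_r}$. The homology of the disk is then that of the complex $\bigoplus_j(\Lambda\cap\Q\alpha_j)\to\Lambda$. This map is an isomorphism, since the simple coroots are a basis of $\Lambda_1$ and the simple roots are a basis of $\Lambda_2$.
\end{proof}

Call $a_0\in H$ \textbf{cyclic} if its only nonzero component lies in $H^0(M,L^h)$ and has simple zeroes. Let $B$ be the set of these $n$ zeroes. By (F3), the $W$-cover of $M\setminus B$ reduces to the group $\la c\ra$, and we may take the monodromy around each point of $B$ to be $c$. Small disks about these points are Coxeter disks for all $a$ near $a_0$. So the local systems are trivial on the part of $H^s$ near $a_0$, and there
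\begin{equation}\label{eq.V}
\V=H_1(M,B;\ft_\Q),\qquad V_i=H_1(M,B;\Lambda_i)/\text{torsion}.
\end{equation}
We may thus use a cyclic point as basepoint, although it lies outside $H^s$ when $r>1$.

\section{The graph $\Gamma$}\label{sec.graph}

We now choose the basepoint and a cell decomposition adapted to it. By \eqref{eq.hyp}, every $L^{d_j}$ is globally generated and $L^h$ is very ample. Write $H=H'\times H^0(M,L^h)$, and fix a general triple $(a',w,v)$ with $a'\in H'$ and $w,v\in H^0(M,L^h)$. Then $f=-w/v:M\to\mathbb P^1$ has degree $n$ and is unramified over $\infty$. It has $2g-2+2n$ simple critical points $t_j$, with distinct critical values $s_j$. Fix a regular value $s_0\in\C$. Our basepoint is $(0,w+s_0v)$, so $B=f^{-1}(s_0)$.

Join $s_0$ to the $s_j$ by paths that meet only at $s_0$. Over the $j$th path there is an arc $e_j$ through $t_j$ joining two distinct points of $B$. These arcs are the edges of $\Gamma$. The complement of the paths is a disk over which $f$ is unramified, so the faces of $\Gamma$ are disks. By the normal form of Clebsch and Hurwitz for simple covers \cite{Fulton}, we may choose the paths and number $B=\{b_1,\dots,b_n\}$ so that
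\begin{equation}\label{eq.clebsch}
\text{$2g+2$ edges join $b_1$ to $b_2$, and two edges join $b_k$ to $b_{k+1}$ for $2\le k<n$.}
\end{equation}

Orient the edges. Let $C_1(\Lambda)$ be the group of chains $x=\sum_e e\otimes x_e$, where $x_e$ is a flat section of $\Lambda$ along $e$. By \eqref{eq.V}, the group $C_1(\Lambda_i)$ maps onto $V_i$. The kernel consists of the chains in $C_1(\Lambda_i)$ that bound a rational $2$-chain. Put
\[
\Delta_i^0=\{e\otimes\alpha: e\in E,\ \alpha\in\Phi_i\}.
\]
This set spans $C_1(\Lambda_i)$, and we use the same notation for its image in $V_i$.

\section{intersection pairings}\label{sec.pairings}

In this section we compute $\la\ ,\ \ra$ and construct $q_i$ and $\partial_i$. At each vertex choose a short slit missing the edges. Trivialize the $\la c\ra$-cover near the vertex off the slit, and number the half-edges $1,\dots,d$ counterclockwise from the slit. Our convention is that a flat section with value $\nu$ just before the slit has value $c\nu$ just after it. For a chain $x$, let $x_j$ be its coefficient on the $j$th half-edge, oriented outward. Define
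\[
\theta(x,y)=\sum_{e\in E}\chi(x_e,y_e)+\sum_{b\in B}\ \sum_{j<k}\chi(x_j,y_k),\qquad\theta_i=m_i\theta .
\]

\begin{proposition}\label{prop.pairing}
With a suitable overall sign convention, $\la x,y\ra=\theta(x,y)-\theta(y,x)$. In particular $\la V_1,V_2\ra\subset\Z$, and $\la\ ,\ \ra_i$ is integral on $V_i$.
\end{proposition}

\begin{proof}
Near a vertex, replace $x$ by a chain on a small counterclockwise circle, with coefficient $\nu_j$ between half-edges $j$ and $j+1$. Here $\nu_0$ and $\nu_d$ are the coefficients on the two sides of the slit. The cycle conditions $\nu_{j-1}=\nu_j+x_j$ and $\nu_0=c\nu_d$ give
\[
\nu_k=\sum_{j>k}x_j-(1-c)^{-1}\sum_jx_j .
\]
Push $y$ slightly to the left of each edge. It crosses the circle where the coefficient is $\nu_k$ at an initial end, and $\nu_{k-1}$ at a terminal end. We may use $\frac12(\nu_{k-1}+\nu_k)$ at both ends, because the two errors $\pm\frac12(x_e,y_e)$ cancel. Counting these crossings with sign $-1$, the vertex contributes
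\[
\sum_{j,k}\chi(x_j,y_k)-\sum_{j>k}(x_j,y_k)-\frac12\sum_k(x_k,y_k).
\]
By Lemma \ref{lem.chi} this equals
\[
\sum_{j<k}\bigl(\chi(x_j,y_k)-\chi(y_j,x_k)\bigr)+\frac12\sum_k\bigl(\chi(x_k,y_k)-\chi(y_k,x_k)\bigr).
\]
Now sum over the vertices.
\end{proof}

The function $\hat q_i(x)=\theta_i(x,x)\bmod2$ on $C_1(\Lambda_i)$ is thus a quadratic refinement of $\la\ ,\ \ra_i$. It equals $1$ on $\Delta_i^0$, and this property determines it. If it descends to $V_i$, we say that \textbf{$q_i$ exists} and call the resulting form $q_i$.

\begin{proposition}\label{prop.q}
The form $q_i$ exists if and only if $n(\nu,\nu)_i\in2\Z$ for all $\nu\in\Pi_i$. This holds if $l$ is even or if $\Pi_i=\Lambda_i$.
\end{proposition}

\begin{proof}
Let $x$ be the boundary of a rational $2$-chain. At a vertex, let $\nu_0,\dots,\nu_d$ be the coefficients of the $2$-chain in the successive sectors. Then $x_k=\nu_k-\nu_{k-1}$ and $\nu_d=c^{-1}\nu_0$. By Lemma \ref{lem.chi},
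\[
\sum_{j<k}\chi(x_j,x_k)=\sum_k\chi(\nu_{k-1}-\nu_0,x_k)=\sum_k\chi(\nu_{k-1},x_k)+(\nu_0,\nu_0).
\]
Suppose an edge $e$ has coefficient $\nu$ on its left and $\nu'$ on its right. Its two ends contribute $\chi(\nu',x_e)+\chi(\nu,-x_e)=-\chi(x_e,x_e)$ to the last sum, and this cancels the term of $e$ in $\theta$. Writing $\nu_b$ for $\nu_0$ at $b$, we get
\[
\theta(x,x)=\sum_{b\in B}(\nu_b,\nu_b).
\]

Now let $x\in C_1(\Lambda_i)$. Then $(c^{-1}-1)\nu_b=\sum_kx_k\in\Lambda_i$, so $\nu_b\in\Pi_i$. Coefficients of adjacent faces agree modulo $\Lambda_i$, so all of them lie in one class $\nu+\Lambda_i$. Conversely, every class in $\Pi_i/\Lambda_i$ occurs, since $W$ acts trivially on this quotient. Modulo $2\Z$, the number $(\nu,\nu)_i$ depends only on the class. Hence $\hat q_i(x)\equiv n(\nu,\nu)_i$. These chains $x$ lie in the radical, so $\hat q_i$ descends exactly when it vanishes on all of them.

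Finally, $h(1-c)^{-1}=-\sum_{k=1}^{h-1}kc^k$ shows that $h\Pi_i\subset\Lambda_i$. So $h(\nu,\nu)_i\in\Z$, and $n=hl$ gives the claim for even $l$. If $\Pi_i=\Lambda_i$, use the evenness of $\Lambda_i$.
\end{proof}

Suppose that $\Phi_i$ is orthogonal. Its positive roots are then a basis of $\Lambda_i$, so there is a $W$-invariant homomorphism $\eta:\Lambda_i\to\F_2$ equal to $1$ on $\Phi_i$. Its kernel is $2\Lambda_2$ if $i=1$, and $\Lambda_1$ if $i=2$. Define
\[
\partial_i\Bigl(\sum e\otimes x_e\Bigr)=\sum\eta(x_e)\,\partial e\in\F_2^B .
\]
The image is the space of even subsets. On a chain $x$ as in the last proof, the coefficient of $b$ is $\eta((c^{-1}-1)\nu_b)$. This is independent of $b$, and by Lemma \ref{lem.chi} it equals $1$ for a suitable class $\nu$. Therefore
\begin{equation}\label{eq.allB}
\partial_i\bigl(\ker(C_1(\Lambda_i)\to V_i)\bigr)=\{\emptyset,B\},
\end{equation}
and $\partial_i$ descends to a surjection $V_i\to P(B)$.

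\section{vanishing cycles}\label{sec.vanishing}

We next find generators for $\Mon$, and show that each root length gives a vanishing lattice.

\begin{proposition}\label{prop.gen}
The group $\Mon$ is generated by the $T^{(i)}_\delta$ with $\delta\in\Delta_i^0$, for all $i$.
\end{proposition}

\begin{proof}
\emph{Reduction to a line.} Let $Z$ be the union of those irreducible hypersurfaces in $H\setminus H^s$ whose meridians act nontrivially on $\V$. The monodromy factors through $\pi_1(H\setminus Z)$. The set $Z$ is invariant under the weighted action of $\C^*$, so it has a reduced, weighted homogeneous equation $F$. It contains no cyclic point, so $F(0,v)\ne0$. By homogeneity, $F(a+s(0,v))$ has degree $\deg F/h$ in $s$, with leading coefficient $F(0,v)$ for every $a$.

Zariski's theorem for a monic polynomial \cite{Bessis2} says that a line in the direction $(0,v)$ carries generators of $\pi_1(H\setminus Z)$ if it meets $Z$ in $\deg F/h$ distinct points. As $(a',w)$ is general, this applies for all but finitely many $\epsilon>0$ to the line
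\[
a_\epsilon(s)=(\epsilon\cdot a',\,w+sv),\qquad s\in\C,
\]
where $\epsilon$ acts with weights $d_j$. We take $\epsilon$ small.

\emph{Away from the critical values.} The branch points of $a_\epsilon(s)$ lie where $w+sv$ is $O(\epsilon^h)$. For $s$ outside fixed small neighborhoods of the $s_j$, they therefore lie in $n$ Coxeter disks about the zeroes of $w+sv$. This is uniform near $s=\infty$, because $v$ has simple zeroes. It remains true as $\epsilon$ decreases to $0$. By Lemma \ref{lem.disks}, the local system there is the one on the cyclic line $a_0(s)$. For $s$ near $s_j$, the same holds for the $n-2$ zeroes far from $t_j$.

\emph{Near a critical value.} Near $t_j$ choose a frame of $L$ and a coordinate $t$ in which $v=1$ and $w+sv=t^2+s-s_j$. Let $y(t)$ represent $a'$ in this frame. Since $a'$ is general, the $z_k(y(t))$ are distinct holomorphic functions near $t=0$. Let $\rho$ exceed their absolute values there. Put $t=\epsilon^{h/2}\tau$ and $s-s_j=\epsilon^h\sigma$, and rescale $\ft/W$ by $\epsilon^{-1}$. The section becomes
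\[
\tau\mapsto\bigl(y(\epsilon^{h/2}\tau),\,\tau^2+\sigma\bigr).
\]
For $|\sigma|\ge2\rho$, the two components of $\{|\tau^2+\sigma|\le\rho\}$ are Coxeter disks, and they remain so as $a'$ is scaled to $0$. So the identification with the cyclic line extends up to the circle $|\sigma|=2\rho$.

On $|\sigma|\le2\rho$ the family converges, as $\epsilon\to0$, to the model $\tau\mapsto(y(0),\tau^2+\sigma)$. The branch points of the model are $\pm\sqrt{z_k-\sigma}$, where $z_k=z_k(y(0))$. They collide only at the $r$ values $\sigma=z_k$, in one nondegenerate pair at a time. This persists under small perturbations, so we may compute in the model.

Fix $\sigma_0$ with $|\sigma_0|=2\rho$. Let $\gamma$ be an embedded path that runs radially from $\sigma_0$ to the disk $|z|\le\rho$, and then inside this disk to some $z_k$, avoiding the others. Let $s_\alpha$ be the monodromy of the $W$-cover of $\{y(0)\}\times\C$ around the corresponding meridian. When $\sigma$ runs around this meridian, the branch points undergo a half twist along the arc $\{\tau:\tau^2+\sigma_0\in\gamma\}$. Both ends of the arc have monodromy $s_\alpha$. Relative to the two Coxeter disks, it is the short arc joining the two zeroes of $\tau^2+\sigma_0$. Transport to $s_0$ along the $j$th path carries the short arc to $e_j$. By Lemma \ref{lem.PL}, our loop acts by $T^{\pm1}_{e_j\otimes\alpha}$.

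These loops, for all $j$ and $\gamma$, generate $\Mon$, because the other punctures of the line come from motions inside Coxeter disks. It remains to see that every root occurs, up to sign, for each $j$. A distinguished system of $r$ paths $\gamma$ gives a factorization of $c$ into $r$ reflections. By (F2), some system gives the simple reflections. Winding it around the disk conjugates them by powers of $c$, and (F1) finishes the proof.
\end{proof}

A \textbf{vanishing lattice} is a lattice $V$ with an integral alternating form and a spanning set $\Delta$, subject to two conditions. The set $\Delta$ is one orbit of the group generated by the transvections $T_\delta$, $\delta\in\Delta$, and it contains two elements with pairing $1$.

\begin{theorem}[Janssen \cite{Janssen}; see also {\cite[Theorem 10]{Schnell}}]\label{thm.janssen}
The group of a vanishing lattice contains every isometry of $V$ that acts trivially on $\mathrm{Hom}(V,\Z)/j(2V)$, where $j(v)=\la v,\cdot\ra$.
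\end{theorem}

Let $\Delta_i$ be the union of the $\Mon$-translates of $\Delta_i^0$. Call two of its elements \textbf{adjacent} if they pair to $\pm1$ under $\la\ ,\ \ra_i$.

\begin{proposition}\label{prop.vanishing}
Both $\Delta_i^0$ and $\Delta_i$ are connected under adjacency, and $(V_i,\la\ ,\ \ra_i,\Delta_i)$ is a vanishing lattice. Hence $\Mon$ contains a principal congruence subgroup of $\Sp(V_1)$, and contains $(T_v^{(i)})^2$ for every $v\in V_i$.
\end{proposition}

\begin{proof}
Let $e$ and $e'$ share exactly one vertex. By Proposition \ref{prop.pairing}, $e\otimes\alpha$ is adjacent to $\pm e'\otimes\alpha$, where $\alpha$ is carried around the vertex on the side without the slit. The slit may be put on either side, and the two transports differ by $c^{\pm1}$. So $e\otimes\alpha$ is connected to every $\pm e\otimes c^k\alpha$. If $\alpha_j,\alpha_k\in\Phi_i$ are joined in the Dynkin diagram, then $e\otimes\alpha_j$ and $e\otimes\alpha_k$ are adjacent, by Lemma \ref{lem.chi}. The simple roots of one length form a connected diagram. Now (F1) and \eqref{eq.clebsch} show that $\Delta_i^0$ is connected.

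Every edge is disjoint from some other edge, by \eqref{eq.clebsch}. So each generator of $\Mon$ fixes an element of $\Delta_i^0$, and therefore preserves the component of $\Delta_i$ containing $\Delta_i^0$. Thus $\Delta_i$ is connected. If $\la\delta,\delta'\ra_i=1$, then $T_\delta T_{\delta'}\delta=\delta'$, so $\Delta_i$ is a single orbit of its own transvections. The last assertion follows from Theorem \ref{thm.janssen}.
\end{proof}

\section{Transvections over finite fields}\label{sec.finite}

In this section we compute the finite groups that appear as quotients of $\Mon$. The forms involved may be degenerate, so we work with tensors rather than linear maps.

Let $Y$ be a finite-dimensional space over $\F_p$ with an alternating form and radical $N$. Make $Y\otimes Y$ a ring acting on $Y$ by
\begin{equation}\label{eq.ring}
(x\otimes y)(x'\otimes y')=\la x',y\ra\,x\otimes y',\qquad(x\otimes y)z=\la z,y\ra x .
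\end{equation}
Let $A^t$ be the transpose of a tensor $A$. The map $A\mapsto-A^t$ is an anti-involution. After adjoining a unit we obtain a group
\[
U(Y)=\{1+A:\ A-A^t=AA^t\}.
\]
It acts on $Y$ by isometries fixing $N$. It contains $T_v=1+v\otimes v$, and $uT_vu^{-1}=T_{uv}$.

For $\phi\in Y^*$ put $(x\otimes y)\phi=\phi(y)x$. If $p=2$ and $q$ is a quadratic refinement, let
\[
U(Y,q)=\{1+A\in U(Y):\ q(A\phi)=\phi(A\phi)\text{ for all }\phi\in Y^*\}.
\]
This is a subgroup. Indeed, if $(1+A)(1+A')=1+A''$, then $A''\phi=A'\phi+A\phi'$ with $\phi'=\phi+\la A'\phi,\cdot\ra$, and so
\[
q(A''\phi)=\phi(A'\phi)+\phi'(A\phi')+\la A'\phi,A\phi'\ra=\phi(A''\phi).
\]
Taking $\phi=\la x,\cdot\ra$ shows that $U(Y,q)$ preserves $q$. It contains $T_v$ when $q(v)=1$.

Let $\mathcal K$ be the kernel of $U(Y)\to\Sp(Y/N)$, and choose a complement $Y'$ to $N$. If $1+A\in\mathcal K$, then $A\in N\otimes Y+Y\otimes N$, and a product of two such tensors lies in $N\otimes N$. So the component of $A$ in $N\otimes Y'$ defines a homomorphism $\beta:\mathcal K\to N\otimes Y'$. The component in $Y'\otimes N$ is its transpose, and $\ker\beta$ is the additive group of symmetric tensors in $N\otimes N$. For $v\in Y$ and $\rho\in N$,
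\begin{equation}\label{eq.eichler}
T_{v+\rho}T_v^{-1}=1+v\otimes\rho+\rho\otimes v+\rho\otimes\rho .
\end{equation}

\begin{lemma}\label{lem.all}
The group $U(Y)$ is generated by the $T_v$, $v\in Y$.
\end{lemma}

\begin{proof}
Transvections generate $\Sp(Y/N)$. The images under $\beta$ of the elements \eqref{eq.eichler} span $N\otimes Y'$, and the $T_\rho$ with $\rho\in N$ generate $\ker\beta$.
\end{proof}

\begin{lemma}\label{lem.kernel}
Let $p=2$, let $\bar\Delta$ span $Y$, and let $\mathcal G$ be generated by the $T_\delta$, $\delta\in\bar\Delta$.
\begin{enumerate}
\item Suppose no quadratic refinement equals $1$ on $\bar\Delta$, and $\bar\Delta+N=\bar\Delta$. Then $\mathcal G\supset\mathcal K$.
\item Suppose a refinement $q$ equals $1$ on $\bar\Delta$, and $\bar\Delta+N_0=\bar\Delta$, where $N_0=\{\rho\in N:q(\rho)=0\}$. If $N_0\ne N$, suppose also that $T_{\rho_1}\in\mathcal G$ for some $\rho_1\in N\setminus N_0$. Then $\mathcal G\supset\mathcal K\cap U(Y,q)$.
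\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho$ lie in $N$ in case (1), and in $N_0$ in case (2). Multiplying the elements \eqref{eq.eichler} for $\delta_1,\dots,\delta_d\in\bar\Delta$ shows that $\mathcal G$ contains
\begin{equation}\label{eq.kappa}
1+v\otimes\rho+\rho\otimes v+\kappa\,\rho\otimes\rho,\qquad v=\sum_j\delta_j,\quad\kappa=d+\sum_{j<k}\la\delta_j,\delta_k\ra .
\end{equation}
In case (1), some relation $\sum\delta_j=0$ has $\kappa=1$, since otherwise $v\mapsto\kappa$ would define a refinement. So $T_\rho\in\mathcal G$, and we conclude as in Lemma \ref{lem.all}.

In case (2), $\kappa=q(v)$ and $\mathcal G\subset U(Y,q)$. Let $1+A\in\mathcal K\cap U(Y,q)$. If $\phi$ vanishes on $N$, then $A\phi\in N$, so $q(A\phi)=\phi(A\phi)=0$. Hence $\beta(1+A)\in N_0\otimes Y'$. Using \eqref{eq.kappa}, we reduce to the case where $A$ is a symmetric tensor in $N\otimes N$.

Take a basis $\{\rho_j\}$ of $N$ consisting of a basis of $N_0$, together with $\rho_1$ if $N_0\ne N$. The elements \eqref{eq.kappa} with $v\in N$ clear the off-diagonal entries of $A$, leaving $A=\sum\kappa_j\rho_j\otimes\rho_j$. The condition defining $U(Y,q)$, applied to the dual basis, gives $\kappa_jq(\rho_j)=\kappa_j$. So $1+A$ is $1$ or $T_{\rho_1}$.
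\end{proof}

We also use the following result of Janssen \cite[Theorem 3.8]{Janssen} and Brown and Humphries \cite{BH}; see \cite[Section 3]{Seven} for this form. The graph of a set of vectors over $\F_2$ joins two of them when their pairing is $1$.

\begin{theorem}\label{thm.E6}
Suppose an alternating space over $\F_2$ has a basis whose graph is connected and contains $E_6$ as an induced subgraph. Let $q$ be the refinement equal to $1$ on the basis. Then the group generated by the transvections of the basis is transitive on the vectors $v$ outside the radical with $q(v)=1$.
\end{theorem}

We apply these results to the following spaces, where $Y_i$ carries the form $\la\ ,\ \ra_i$ modulo $p$:
\begin{equation}\label{eq.Y}
Y_1=V_1/pV_1\quad\text{if }p\ne m,\qquad\qquad Y_1=V_1/mV_2,\quad Y_2=V_2/V_1\quad\text{if }p=m.
\end{equation}
For the rest of this section $p=2$. If $q_i$ exists, it descends to $Y_i$. For $m=2$ this follows from $\theta_1(2y,2y)=2\theta_2(y,y)$ and $\theta_2(x,x)=2\theta_1(x,x)$. Put $U_i=U(Y_i,q_i)$ if $q_i$ exists, and $U_i=U(Y_i)$ otherwise. In the second case no refinement on $Y_i$ equals $1$ on the image of $\Delta_i^0$, since it would pull back to $\hat q_i$.

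Let $\mathcal G_i\subset U_i$ be generated by the transvections of the image of $\Delta_i^0$. By Proposition \ref{prop.vanishing}, this image lies in a single $\mathcal G_i$-orbit $\bar\Delta$, and $T_\delta\in\mathcal G_i$ for all $\delta\in\bar\Delta$.

\begin{proposition}\label{prop.mod2}
If $\Phi_i$ is not orthogonal, then $\mathcal G_i=U_i$. If $\Phi_i$ is orthogonal, then $\partial_i$ identifies $Y_i/N$ with $P(B)$, and $\mathcal G_i$ consists of the elements of $U_i$ that act on $P(B)$ by a permutation of $B$.
\end{proposition}

\begin{proof}
Suppose first that $\Phi_i$ is not orthogonal. Choose $\alpha,\alpha'\in\Phi_i$ with $(\alpha,\alpha')_i=-1$, so that $\alpha+\alpha'\in\Phi_i$. Order them so that $\chi_i(\alpha,\alpha')$ is odd and $\chi_i(\alpha',\alpha)$ is even. Take a path of edges through $b_1,\dots,b_6$, and call these edges $e_1,\dots,e_5$. Put the slits on its left and trivialize along its right. By Proposition \ref{prop.pairing}, modulo $2$,
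\[
\la e_k\otimes\lambda,e_k\otimes\mu\ra_i\equiv(\lambda,\mu)_i,\qquad\la e_k\otimes\lambda,e_{k+1}\otimes\mu\ra_i\equiv\chi_i(\lambda,\mu).
\]
So $e_1\otimes\alpha$, $e_2\otimes\alpha$, $e_3\otimes\alpha$, $e_4\otimes\alpha'$, $e_5\otimes\alpha'$ form a chain. Both $\chi_i(\alpha,\alpha+\alpha')$ and $\chi_i(\alpha+\alpha',\alpha')$ are even, so $e_3\otimes(\alpha+\alpha')$ is joined only to the middle vertex. This is an $E_6$. Its Gram matrix is invertible modulo $2$, so $\dim Y_i/N\ge6$.

Extend these six chains within $\Delta_i^0$ to a basis of $C_1(\Lambda_i)\otimes\F_2$ with connected graph. This is possible: as long as the span is proper, connectedness of $\Delta_i^0$ supplies an element outside the span and not orthogonal to it. Apply Theorem \ref{thm.E6} and project to $Y_i$. If $q_i$ exists, we get $\bar\Delta=\{v\notin N:q_i(v)=1\}$. If not, every vector has a lift with $\hat q_i=1$, so $\bar\Delta=Y_i\setminus N$.

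Suppose $q_i$ exists and $q_i(\rho_1)=1$ for some $\rho_1\in N$. Lift a basis of a three-dimensional isotropic subspace of $Y_i/N$ to vectors with $q_i=0$, and let $Y''$ be their span. Then $\rho_1+z\in\bar\Delta$ for $0\ne z\in Y''$, and
\[
\prod_{z\in Y''}T_{\rho_1+z}=1+\sum_{z\in Y''}(\rho_1+z)\otimes(\rho_1+z)=1,
\]
because a polynomial of degree at most two sums to zero over $\F_2^3$. So $T_{\rho_1}\in\mathcal G_i$.

In every case Lemma \ref{lem.kernel} now gives $\mathcal G_i\supset\mathcal K\cap U_i$, and we need only compare images in $\Sp(Y_i/N)$. If $q_i$ exists and vanishes on $N$, the image of $U_i$ lies in the orthogonal group of $Y_i/N$. In dimension at least six, that group is generated by the $T_v$ with $q_i(v)=1$ \cite{Taylor}, so it is the image of $\mathcal G_i$. Otherwise the image of $\mathcal G_i$ contains all transvections, and is $\Sp(Y_i/N)$.

Now suppose that $\Phi_i$ is orthogonal. From the description of $\ker\eta$, the class $\bar e\in Y_i$ of $e\otimes\alpha$ is independent of $\alpha\in\Phi_i$, and $\partial_i$ factors through $Y_i$. Also $\chi_i(\lambda,\mu)$ is even if either argument lies in $\ker\eta$, so $\chi_i(\lambda,\mu)\equiv\eta(\lambda)\eta(\mu)$. Hence $\la\bar e,\bar e'\ra_i$ is the number of common endpoints modulo $2$. The form on $Y_i$ is thus the pullback of the nondegenerate intersection form on $P(B)$, and $N=\ker\partial_i$.

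By \eqref{eq.allB}, $N$ is the image of the space of mod $2$ cycles of $\Gamma$. By \eqref{eq.clebsch}, it is spanned by the vectors $\rho=\bar e+\bar e'$, where $e$ and $e'$ have the same endpoints. If $q_i$ exists, it vanishes on these. We have $\bar e+\rho\in\bar\Delta$, and $\mathcal G_i$ fixes $\rho$ and is transitive on $\bar\Delta$, so $\bar\Delta+\rho=\bar\Delta$. Lemma \ref{lem.kernel} gives $\mathcal G_i\supset\mathcal K\cap U_i$. Finally, $T_{\bar e}$ acts on $P(B)$ by exchanging the endpoints of $e$, and these transpositions generate the symmetric group.
\end{proof}

\section{The monodromy group}\label{sec.monodromy}

We can now identify $\Mon$, one prime at a time. Identify $\V\otimes\V$ with $\mathrm{End}(\V)$ by \eqref{eq.ring}, so that $T^{(i)}_v=1+m_i\,v\otimes v$. Choose a splitting $V_2=V'\oplus V''$ with $V_1=V'\oplus mV''$, and put
\begin{align*}
R&=(V_1\otimes V_2)\cap(V_2\otimes V_1)=V_1\otimes V_1+m\,V_2\otimes V_2\\
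&=(V'\otimes V')\oplus m\bigl((V'\otimes V'')\oplus(V''\otimes V')\oplus(V''\otimes V'')\bigr).
\end{align*}
Since $\la V_1,V_2\ra\subset\Z$, this is a ring. It has a basis permuted by transposition, and its symmetric elements are spanned by the $m_i\,v\otimes v$ with $v\in V_i$.

For an ideal $J$ of $R$ stable under transposition, let $U(J)$ be the group of symplectic $u$ with $u-1\in J$. We use the same notation over $\Z_p$, marking completions with a subscript $p$. Condition (a) of Theorem \ref{thm.main}, for all $i$ together, says exactly that $u\in U(R)$. By Proposition \ref{prop.gen}, $\Mon\subset U(R)$.

Fix a prime $p$, and put
\[
I=pR\quad\text{if }p\ne m,\qquad\qquad I=V_1\otimes mV_2+mV_2\otimes V_1\quad\text{if }p=m.
\]
Using $\la V_1,V_2\ra\subset\Z$ and the splitting, one checks that $I$ is an ideal, that $I^2\subset pR\subset I$, and that
\[
R/I\cong\prod_iY_i\otimes Y_i,\qquad m_i\,x\otimes y\mapsto\bar x\otimes\bar y\quad(x,y\in V_i),
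\]
as rings, with the $Y_i$ of \eqref{eq.Y}. This gives a homomorphism $U(R_p)\to\prod_iU(Y_i)$ with kernel $U(I_p)$. When $p=m$, it sends $T_v^{(i)}$ to $T_{\bar v}$ in the $i$th factor and to $1$ in the other. Let $\Mon_p$ be the closure of $\Mon$ in $U(R_p)$.

\begin{lemma}\label{lem.local}
An element of $U(R)$ lies in $\Mon$ if it lies in $\Mon_p$ for every $p$.
\end{lemma}

\begin{proof}
The closure of $\Mon$ in $\prod_p\Sp(V_1\otimes\Z_p)$ contains $1+t\,m_i\,\delta\otimes\delta$ for all $t\in\prod_p\Z_p$ and $\delta\in\Delta_i^0$. Taking $t$ supported at one prime, we see that the closure is $\prod_p\Mon_p$. So the given element is congruent to an element of $\Mon$ to any level. By Proposition \ref{prop.vanishing}, $\Mon$ contains a principal congruence subgroup.
\end{proof}

The next lemma contains the interaction between the two root lengths.

\begin{lemma}\label{lem.I}
For every $p$, the group $\Mon_p$ contains $U(I_p)$.
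\end{lemma}

\begin{proof}
We first show that $\Mon_p\supset U(pR_p)$. By Proposition \ref{prop.vanishing}, $\Mon_p$ contains $1+p^km_i\,v\otimes v$ for all $k\ge1$ and $v\in V_i$. Let $u=1+p^kA\in U(p^kR_p)$. Then $A-A^t=p^kAA^t$, so modulo $pR_p$ the tensor $A$ is a sum of tensors $m_i\,v\otimes v$. Multiplying $u$ by an element of $\Mon_p$, we can therefore move it into $U(p^{k+1}R_p)$. Since $\Mon_p$ is closed, it contains $u$.

It remains to treat $p=m$. Here $I/mR=(Y_1\otimes Y_2)\oplus(Y_2\otimes Y_1)$, where $x\otimes my$ maps to $\bar x\otimes\bar y$ for $x\in V_1$, $y\in V_2$. Since $I^2\subset mR$, taking the component of $u-1$ in $Y_1\otimes Y_2$ is a homomorphism
\[
\psi:U(I_p)\to Y_1\otimes Y_2 .
\]
The other component is the transpose of this one, so $\ker\psi=U(pR_p)$. Conjugation by $u\in\Mon$ acts on tensors by $u\otimes u$. Hence $\psi(\Mon_p\cap U(I_p))$ is a $\Mon$-invariant subgroup, and we must show that it is everything.

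Let $\alpha$ and $\alpha'$ be the long and short simple roots that are joined in the Dynkin diagram. Put $\delta=e\otimes\alpha\in\Delta_1$ and $\delta'=e\otimes\alpha'\in\Delta_2$. Lemma \ref{lem.chi} gives $\la\delta,\delta'\ra=\pm(\alpha,\alpha')=\mp1$. So $\delta''=T_{\delta'}\delta=\delta\pm m\delta'$ lies in $\Delta_1$, and
\[
T_{\delta''}T_\delta^{-1}\equiv1\pm m(\delta\otimes\delta'+\delta'\otimes\delta)\pmod{mR}.
\]
This is an element of $\Mon\cap U(I)$ whose image under $\psi$ is $\pm\bar\delta\otimes\bar\delta'$.

The group generated by the transvections of $\Delta_1$ is transitive on $\Delta_1$ and acts trivially on $Y_2$. The same holds with the indices exchanged. So the subgroup contains $\bar\delta\otimes\bar\delta'$ for all $\delta\in\Delta_1$ and $\delta'\in\Delta_2$, and these tensors span $Y_1\otimes Y_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
The first assertion is Proposition \ref{prop.gen}. For the second, let $u=1+A\in U(R)$, and first take $p=2$. Let $\bar A$ be the image of $A$ in $Y_i\otimes Y_i$. As $x$ runs over $V_i^+$, the functional $\phi=\la x,\cdot\ra_i\bmod2$ runs over $Y_i^*$. The vector $Ax$ reduces to $\bar A\phi$, and $\la ux,x\ra_i\equiv\phi(\bar A\phi)$. So (b) says that $1+\bar A\in U_i$. If $m=3$, the lattices $V_1$ and $V_2$ agree over $\Z_2$, and their forms agree modulo $2$, so the two instances of (b) are the same condition on $Y_1$.

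By Proposition \ref{prop.mod2}, conditions (b) and (c) together therefore say that the image of $u$ lies in $\prod_i\mathcal G_i$. This product is also the image of $\Mon$. For $m\le2$ that follows at once from Proposition \ref{prop.gen}. For $m=3$, the generators of $\Mon$ coming from $\Delta_2^0$ reduce to transvections $T_v$ with $q_1(v)=1$, and these lie in $U_1=\mathcal G_1$. In particular, every element of $\Mon$ satisfies (a), (b) and (c).

Conversely, let $u$ satisfy the three conditions. We have just seen that its image for $p=2$ lies in the image of $\Mon$. For odd $p$, the group $\Mon_p$ contains $(T_v^{(i)})^2$, and hence $T_v^{(i)}$, for every $v\in V_i$. By Lemma \ref{lem.all} it maps onto $\prod_iU(Y_i)$. Lemma \ref{lem.I} now gives $u\in\Mon_p$ for every $p$, and Lemma \ref{lem.local} gives $u\in\Mon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.main}]
Finite index is part of Proposition \ref{prop.vanishing}. In types $E_8$, $F_4$ and $G_2$ we have $\Pi_i=\Lambda_i$, so the $q_i$ exist, and no $\Phi_i$ is orthogonal. By \eqref{eq.V} and Poincar\'e--Lefschetz duality, the dual of $V_1$ is the image of $H_1(M\setminus B;\Pi_2)$. Since $\Pi_2=\Lambda_2$, this image lies in $V_2$. So $V_1$ and $V_2$ are dual to each other, and $V_i^+=V_i$. Now (a) says that $u$ preserves $V_i$, and (b) says that it preserves $q_i$.
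\end{proof}

\section{genus 2}\label{sec.genus2}

This section treats the case excluded by \eqref{eq.hyp}, namely $\fg=\mathfrak{sl}_2$, $g=2$ and $L=K$. The answer here has a different shape.

Write $M$ as $y^2=f(x)$, where $f$ has roots $p_1,\dots,p_6$. A quadratic differential is $\varphi(x)(dx/y)^2$ with $\deg\varphi\le2$. It lies in $H^s$ when the zeroes $x_1,x_2\in\mathbb P^1$ of $\varphi$ are distinct and differ from the $p_j$. As observed in \cite{Copeland}, $\pi_1(H^s)$ is thus generated by the loop of scalars and by lifts of the $2$-braids on the six-punctured sphere.

The cameral curve is a $(\Z/2)^2$-cover of $\mathbb P^1$. Its three intermediate quotients are $M$, a rational curve, and the genus $3$ curve $\Sigma:z^2=f(x)\varphi(x)$. Hence $\V=H_1(\Sigma,\Q)$. Write $\Sp_6(\Z)$ for the symplectic group of $H_1(\Sigma,\Z)$, and use the intersection form of $\Sigma$ to define transvections.

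Choose arcs from $x_1$ to $x_2,p_1,\dots,p_6$, disjoint except at $x_1$, and let $\delta,\delta_1,\dots,\delta_6\in H_1(\Sigma,\Z)$ be the loops over them. The $\delta_j$ form a basis, any two of them pair to $\pm1$, and $\delta\equiv\sum\delta_j\pmod2$. The scalar loop acts by $-1$. Up to sign, the half twist of $x_1$ and $x_2$ acts by $T_\delta$, and pushing $x_1$ around $p_j$ acts by $T_{\delta_j}^2$. So
\[
\Mon=\la-1,\ T_\delta,\ T_{\delta_1}^2,\dots,T_{\delta_6}^2\ra .
\]

\begin{theorem}\label{thm.genus2}
In this case $\Mon$ is the full preimage in $\Sp_6(\Z)$ of the subgroup of $\Sp_6(\Z/4)$ generated by $T_\delta$ and the $T_{\delta_j}^2$. That subgroup has order $2^{13}$.
\end{theorem}

\begin{proof}
Let $\Mon'$ be generated by $T_\delta$ and the $T_{\delta_j}^2$. The braids that move only $x_1$ form a normal subgroup of the pure mapping class group of the eight-pointed sphere. By A'Campo \cite{ACampo}, the lifts of the latter group to $\Sigma$ act through a group containing the level $2$ subgroup of $\Sp_6(\Z)$. So $\la-1,T_\delta^2,T_{\delta_j}^2\ra$ is an infinite normal subgroup of a subgroup of finite index. By the normal subgroup theorem \cite{Margulis} and the congruence subgroup property \cite{BMS}, $\Mon'$ contains a principal congruence subgroup. As in Lemma \ref{lem.local}, it is determined by its closures $\Mon'_p$.

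For odd $p$, the group $\Mon'_p$ contains the $T_{\delta_j}$. These generate the image of the braid group on seven strands, which contains the level $2$ subgroup \cite{ACampo}. Hence $\Mon_p'=\Sp_6(\Z_p)$. For $p=2$ and $k\ge2$, we have, modulo $2^{k+1}$,
\[
T_{\delta_j}^{2^k}\equiv1+2^k\delta_j\otimes\delta_j,\qquad[T_{\delta_j}^2,T_{\delta_{j'}}^{2^{k-1}}]\equiv1+2^k(\delta_j\otimes\delta_{j'}+\delta_{j'}\otimes\delta_j)\quad(j\ne j').
\]
These tensors span all symmetric tensors. Successive approximation, as in Lemma \ref{lem.I}, shows that $\Mon'_2$ contains the level $4$ subgroup. Hence so does $\Mon'$.

Modulo $2$, the group $\Mon'$ has order $2$. The kernel of this reduction is generated by $T_\delta^2$, the $T_{\delta_j}^2$ and the $T_{\delta_j\pm\delta}^2$. Modulo $4$, it therefore consists of the elements $1+2A$ with $A$ in the $\F_2$-span of
\[
\delta_j\otimes\delta_j,\qquad\delta\otimes\delta,\qquad\delta\otimes\delta_j+\delta_j\otimes\delta .
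\]
The first six tensors give the diagonal. Off the diagonal, the others are the adjacency matrices of the complete graph and of the stars on six vertices. The stars span the five-dimensional space of cuts, which does not contain the complete graph. So the span has dimension $12$, and the order is $2^{13}$.

Finally, the identity endomorphism is $\sum_{j\ne j'}\delta_j\otimes\delta_{j'}$ modulo $2$, which lies in this span. Thus $-1\in\Mon'$, and $\Mon=\Mon'$.
\end{proof}

\section{A note on reductive groups}\label{sec.reductive}

We end by removing the assumption that $G$ is simple.

\begin{theorem}
Let $G$ be a connected complex reductive group, let $g\ge2$, and suppose $L=K$ or $l>2g-2$. The monodromy group of the Hitchin map of $G$ is the product of the groups given by Theorems \ref{thm.main} and \ref{thm.genus2} for the simple factors of $\fg$. It acts trivially on the summand of $\V$ that comes from the center.
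\end{theorem}

\begin{proof}
Write $\fg=\mathfrak z\oplus\bigoplus_k\fg_k$. Then $H=H_{\mathfrak z}\times\prod_kH_k$ and $\V=H_1(M,\mathfrak z_\Q)\oplus\bigoplus_k\V_k$. The first summand is a constant local system, and $\V_k$ is pulled back from $H_k^s$. The set $H^s$ is Zariski open and dense in the smooth variety $H_{\mathfrak z}\times\prod_kH_k^s$. Therefore $\pi_1(H^s)$ maps onto $\prod_k\pi_1(H_k^s)$.
\end{proof}

\end{document}
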